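# Global well-posedness of three dimensional Maxwell–Dirac up to the sharp logarithmic threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove global well-posedness and modified scattering for the massless Maxwell–Dirac equations on $\mathbb R^{1+3}$, for data within a logarithm of the scale-critical space $L^2\times\dot H^{-1/2}$ in both regularity and decay. The spinor is small and has $\theta>1/2$ logarithmic derivatives in $L^2$. The electromagnetic field may be large. The exponent $1/2$ is sharp: for every $\theta<1/2$, and in particular in the critical space, the flow map is discontinuous at the origin in every gauge. The main new estimate bounds the integral of the retarded potential along arbitrary causal curves.

## 1. Introduction

We work on $\mathbb R^{1+3}$ with the metric $\mathrm{diag}(+1,-1,-1,-1)$. Let $\alpha^0=I$, and let $\alpha^1,\alpha^2,\alpha^3$ be Hermitian $4\times4$ matrices with $\alpha^j\alpha^k+\alpha^k\alpha^j=2\delta^{jk}I$. For a real 1-form $A$ and $\mathbb C^4$-valued functions $u,w$, put
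$$\alpha(A)=\alpha^\mu A_\mu,\qquad \mathcal D_A=\alpha^\mu\partial_\mu+i\alpha(A),\qquad J^\mu[u,w]=\operatorname{Re}\langle u,\alpha^\mu w\rangle,\qquad J[u]=J[u,u].$$
With $F=dA$, the massless Maxwell–Dirac equations are
$$\partial^\mu F_{\mu\nu}=J_\nu[\psi],\qquad \mathcal D_A\psi=0.\tag{MD}$$
They are invariant under the gauge transformations $(A,\psi)\mapsto(A-d\chi,e^{i\chi}\psi)$, and they conserve the charge $Q=\|\psi(t)\|_{L^2}^2$. By Gauss's law, the initial electric field is $E^{df}+\nabla\Delta^{-1}|\psi_0|^2$ with $E^{df}$ divergence free. The free data are therefore $\psi_0$ and $F^{df}=(E^{df},B)$. The scale-critical space for them is $L^2\times\dot H^{-1/2}$.

Gavrus and Oh [GO] proved global well-posedness for small critical data in dimensions $d\ge4$, and left $d=3$ open. We show that their statement fails when $d=3$, and that it holds after a logarithmic correction.

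For the spinor we use the norm
$$\|\psi_0\|_\theta=\|\log^\theta(2+|D|)\psi_0\|_{L^2}+\|\log^8(2+|x|)\psi_0\|_{L^2}.$$
For the field, regard $E^{df}$ and $B$ as 2-forms and transfer them to $\mathbb S^3$ by stereographic projection. With $P_\mu$ the dyadic spectral projections on $\mathbb S^3$, set
$$\|F^{df}\|_{\mathcal F_k}=\sum_{\mu\ge1}\log^k(2\mu)\,\mu^{-1/2}\|P_\mu F^{df}\|_{L^2(\mathbb S^3)}.$$
Without the logarithm, and with an $\ell^2$ sum, this is equivalent to the $\dot H^{-1/2}(\mathbb R^3)$ norm.

**Theorem 1.1** (Global well-posedness and scattering). *Let $\theta>1/2$ and $R\ge1$. There is $\epsilon_*=\epsilon_*(\theta,R)>0$ such that the following hold for data with*
$$\|\psi_0\|_\theta<\epsilon_*,\qquad \|F^{df}\|_{\mathcal F_7}<R.\tag{1.1}$$

1. *If the data are smooth, then (MD) has a smooth solution on $\mathbb R^{1+3}$, unique up to gauge.*
2. *In the gauge of Section 4, the data-to-solution map extends continuously from a dense set of smooth data to all data satisfying (1.1), with values*
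$$(\psi,F)\in C_b([0,\infty);L^2)\times C([0,\infty);H^{-1/2}_{loc}).$$
*The limits solve (MD) in the sense of distributions, and*
$$\sup_{t\ge0}\|\psi(t)-\psi'(t)\|_{L^2}\lesssim\|\psi_0-\psi_0'\|_{L^2}+\|F^{df}-F'^{df}\|_{\mathcal F_5}.$$
3. *The spinor scatters up to a gauge transformation: in the same gauge, there is a free wave $\psi^+$ with $\|\psi(t)-\psi^+(t)\|_{L^2}\to0$ as $t\to\infty$.*

*The analogous statements hold for $t\le0$.*

**Theorem 1.2** (Sharpness). *There are $c_0>0$ and data $\psi_0^n\in C_c^\infty(\{|x|<1\})$, $F^{df}=0$, with global smooth solutions, such that*
$$\|\psi_0^n\|_\theta+\|F^n(0)\|_{H^{-1/2}}\to0\quad\text{for every }\theta<\tfrac12,\qquad \|F^n(1)\|_{H^{-1/2}(|x|<3)}\ge c_0.$$
*The divergence-free part of $F^n(1)$ is also bounded below in $\dot H^{-1/2}$.*

Thus the continuity statement of [GO, Theorem 1.1] is false for $d=3$.

*Remark 1.3.* For smooth $\psi_0$ supported in the unit ball with $\|\nabla\psi_0\|_{L^2}\le\lambda\|\psi_0\|_{L^2}$, the proof gives a global solution as soon as $Q\log(2+\lambda)$ is small. The frequency may therefore be exponentially large in $1/Q$.

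The exponents $7$ and $8$ have not been optimized. We do not settle the endpoint $\theta=1/2$, the massive case, or global regularity under smallness of the charge alone.

### 1.1. Previous work

The local theory on $\mathbb R^{1+3}$ goes back to Gross [Gr] and Bournaveas [Bo]. D'Ancona, Foschi and Selberg [DFS] proved local well-posedness for $(\psi,F)\in H^s\times H^{s-1/2}$, $s>0$, for any mass. Selberg and Tesfahun [ST] proved ill-posedness below $L^2$ and recorded the charge class as open. In two space dimensions the charge class is subcritical, and it was treated by D'Ancona and Selberg [DS].

The global theorems in three dimensions require data that are much smoother than critical and decay polynomially. See Georgiev [Ge], Flato–Simon–Taflin [FST], Herr–Ifrim–Spitz [HIS] and Cho–Lee [CL1]. The conformal method used below is that of Choquet-Bruhat and Christodoulou [CBC]. It was developed for (MD) with zero total charge in [GM], and for finite energy Maxwell–Klein–Gordon fields in [NT]. Cho and Lee [CL2] recently used positivity of the retarded interaction to rule out linear scattering in the massive case.

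### 1.2. Main ideas

*Causal curves.* The current $J[\psi]$ is future causal, and in three dimensions so is its retarded potential. If a causal 1-form has bounded integrals along all causal curves, then it is dominated by $dW$ for a bounded time function $W$. Its action on a spinor is then controlled by the charge flux through the level sets of $W$. This replaces the frequency space analysis of the cubic term in [DFS, GO]. It is related to the ghost weights of Alinhac [Al] and the null frame spaces of Tataru [Ta].

*An isometry on the light cone.* The trace of a free wave on a light cone is an isometric image of the increments of its plane wave profile. It follows that the integrals above grow only logarithmically in the frequency. They are quadratic in $\psi$, which accounts for the exponent $1/2$.

*Regularity from symmetry.* On the Einstein cylinder, the Coulomb phase that diverges as $t\to\infty$ is absorbed into the gauge. The flow is then Lipschitz in $L^2$. We propagate logarithmic regularity by comparing a solution with its translates.

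## 2. Preliminaries

### 2.1. Notation and conventions

Implicit constants may depend on $\theta$ and $R$. We identify vectors with covectors, and *causal* means future causal. We write $V\le V'$ if $V'-V$ is causal. A covector $V$ is causal exactly when $\alpha(V)\ge0$, and $V\cdot J[u]=\langle u,\alpha(V)u\rangle$. Consequently
$$\pm2J[u,w]\le sJ[u]+s^{-1}J[w]\qquad(s>0).\tag{2.1}$$
If $\pm A\le V$ and $\pm j\le J$, then
$$|A\cdot j|\le V\cdot J,\qquad |\langle e,\alpha(A)u\rangle|^2\le(V\cdot J[e])(V\cdot J[u]).\tag{2.2}$$

We also need the following bound for any four spinors:
$$|\langle e,\alpha(J[u,\varphi])w\rangle|\lesssim(J[u]\cdot J[e])^{\frac12}(J[\varphi]\cdot J[w])^{\frac12}+(J[\varphi]\cdot J[e])^{\frac12}(J[u]\cdot J[w])^{\frac12}.\tag{2.3}$$
To prove it, take $\alpha^j=\mathrm{diag}(\sigma^j,-\sigma^j)$ with the Pauli matrices $\sigma^j$. Each $J[u]$ is a sum of two causal currents. The map $u\mapsto\sigma^2\bar u$ converts the lower block into the upper one, up to complex conjugation. For two-component spinors, (2.3) follows from the Fierz identity
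$$\langle u,\sigma^\mu\varphi\rangle\langle e,\sigma_\mu w\rangle=2\,\overline{\det(u,e)}\det(\varphi,w).$$

We write $\mathcal E(z)=\delta(z\cdot z)$ for the invariant measure on the light cone, and $\mathcal E_\pm$ for its future and past halves. The retarded fundamental solution of the wave equation is $\mathcal E_+/2\pi$.

### 2.2. The Einstein cylinder

Let $\mathbb E=\mathbb R_\tau\times\mathbb S^3$, and let $\varrho$ be the distance to the south pole $i^0$. The Penrose map $t\pm|x|=\tan\frac12(\tau\pm(\pi-\varrho))$ embeds $\mathbb R^{1+3}$ conformally in $\mathbb E$. The half-space $t\ge0$ becomes
$$\mathcal M=\{0\le\tau<\varrho\}\subset[0,\pi]\times\mathbb S^3.$$

The system (MD) is conformally invariant [CBC]. The 1-form $A$ and the 3-form $*J$ are unchanged, while $\psi$ is multiplied by a smooth invertible matrix. In particular, the integrals $\int V\cdot J$ and $\int\langle u,\mathcal D_Aw\rangle$ are invariant.

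The group $G=\mathbb R\times SU(2)$ acts on $\mathbb E$ by time translation and left multiplication. In a left-invariant frame, $\mathcal D_0$ commutes with the translations $\varphi\mapsto\varphi^g$. A *chart* is the Penrose map composed with an element of $G$. A causal curve with both endpoints in a chart stays in that chart.

### 2.3. Logarithmic regularity

Let $r_i=2^{-2^i}$. For an $SU(2)$-invariant norm $E$, define
$$\Delta_E(\varphi;r)=\sup_{g\in SU(2),\,|g|\le r}\|\varphi^g-\varphi\|_E,\qquad \|\varphi\|_{E^\sharp}=\|\varphi\|_E+\sum_{i\ge0}2^{i/2}\Delta_E(\varphi;r_i).$$

In proving Theorem 1.1 we may assume $\theta\le1$. Truncating $\psi_0$ to $|x|,|\xi|\lesssim L$ makes an $L^2$ error $O(\log^{-\theta}L)\|\psi_0\|_\theta$. The truncated spinor has $H^1(\mathbb S^3)$ norm $O(L^3)\|\psi_0\|_{L^2}$. Taking $L=r^{-1/4}$ gives
$$\Delta_{L^2}(\psi_0;r)\lesssim\log^{-\theta}(1/r)\|\psi_0\|_\theta,\qquad \|\psi_0\|_{(L^2)^\sharp}\lesssim\|\psi_0\|_\theta.\tag{2.4}$$

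## 3. Function spaces

Spacetime norms are taken over $I\times\mathbb S^3$, where $I=[-4,8]$. Functions on a smaller slab are extended by zero.

### 3.1. The space $K$ and the flux

For a causal 1-form $V$, let $\|V\|_K=\sup_\gamma\int_\gamma V$, the supremum being over causal curves. For a general real 1-form, let $\|A\|_K=\inf\{\|V\|_K:\pm A\le V\}$. For a causal current $J$, let
$$\mathrm{Fl}(J)=\sup\Big\{\int J\cdot dW:\ W\in C^\infty(\mathbb E;[0,1]),\ dW\text{ causal}\Big\}.$$

If $J$ is continuous on a slab, then $\mathrm{Fl}(J)$ bounds its flux through every achronal graph. This includes light cones and the slices of constant $\tau$ or $t$. If $\mathcal D_A\varphi=0$ with $A$ real, the divergence theorem gives $\mathrm{Fl}(J[\varphi])\le\|\varphi(0)\|_{L^2}^2$.

**Lemma 3.1.** *For causal $V$ and $J$, we have $\int V\cdot J\le\|V\|_K\,\mathrm{Fl}(J)$.*

*Proof.* Let $W_V(x)$ be the supremum of $\int_\gamma V$ over causal curves ending at $x$. Then $0\le W_V\le\|V\|_K$, and $W_V$ increases along a causal curve $\gamma$ by at least $\int_\gamma V$. Averaging over $G$ against a smooth probability density $\eta$ gives
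$$\eta*V\le d(\eta*W_V).\tag{3.1}$$
Integrate against $J$, let $\eta$ concentrate at the identity, and apply Fatou's lemma. ∎

### 3.2. The spaces $X$ and $N$

Let $B_n\subset\mathbb R^{1+3}$ be the Euclidean ball of radius $n$. Choose $\zeta_n\in C_c^\infty(B_{2n};[0,1])$ equal to $1$ on $B_n$. Let $\eta_M=M^4\eta(M\,\cdot)$ be an even nonnegative mollifier on $\mathbb R^{1+3}$, with $\eta(0)>0$ and $\operatorname{supp}\eta\subset B_1$. Define
$$\Lambda_n(J)=\sup_{\gamma\subset B_{9n}\text{ causal}}\int_\gamma\mathcal E*J,$$
$$\|\varphi\|_X^2=\mathrm{Fl}(J[\varphi])+\sup_{g\in G,\ n\ge1,\ M\ge2}\frac{c_n}{\log M}\,\Lambda_n\big(\eta_M*J[\zeta_n\varphi^g]\big).$$
Here $c_n=1/C_n$, with $C_n$ from Proposition 7.2. Free waves therefore satisfy $\|\varphi\|_X\lesssim\|\varphi(0)\|_{L^2}$. The norm $X$ is $SU(2)$-invariant. It does not increase under multiplication by a scalar function of modulus at most one.

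For source terms, set $\|f\|_N=\inf\|V\|_K^{1/2}\|h\|_{L^2}$. The infimum is over causal $V$ and $h\ge0$ such that, pointwise,
$$|\langle e,f\rangle|\le h\,(V\cdot J[e])^{1/2}\qquad\text{for all }e\in\mathbb C^4.$$
The triangle inequality follows from Cauchy–Schwarz. By (2.2) and Lemma 3.1,
$$\|\alpha(A)\varphi\|_N\le\|A\|_K\mathrm{Fl}(J[\varphi])^{\frac12},\qquad \int|\langle\varphi,f\rangle|\le\|\varphi\|_X\|f\|_N,\qquad \|f\|_{L^1}\lesssim\|f\|_N\lesssim\|f\|_{L^2}.\tag{3.2}$$

### 3.3. Atoms

Let $\tau_1\le\pi$ and $r\le1/2$. A continuous spinor $u$ on $[0,\tau_1]\times\mathbb S^3$ is an *$r$-atom* if
$$\|u\|_X\le1,\qquad\sup_\tau\|u(\tau)\|_{C^1}\le r^{-3}.$$
Let $\mathsf P_r$ denote averaging over $SU(2)$ against a central bump function of width $r$. Then $\mathsf P_r\varphi$ is an $O(\|\varphi\|_X)$ multiple of an $r$-atom. We have
$$\mathsf P_{r_i}-\mathsf P_{r_{i-1}}=\mathsf P_{r_i}(1-\mathsf P_{r_{i-1}})-\mathsf P_{r_{i-1}}(1-\mathsf P_{r_i}).$$
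Hence every continuous $\varphi\in X^\sharp$ can be written with $r_i$-atoms $u_i$ as
$$\varphi=\sum_ia_iu_i,\qquad\sum_i\log^{1/2}(1/r_i)\,|a_i|\lesssim\|\varphi\|_{X^\sharp}.\tag{3.3}$$

## 4. Decomposition of the nonlinearity

### 4.1. The retarded potential

For $x,y\in\mathbb S^3$ let $\chi=\operatorname{dist}(x,y)$. The superscripts $\parallel$ and $\perp$ refer to the geodesic from $y$ to $x$. For a current $j$ on $[0,\pi]\times\mathbb S^3$, define a 1-form at $(\tau,x)$ by
$$\mathcal A[j](v)=\frac1{4\pi}\int_{\chi<\tau}\big[\cos\chi\,(v^0j^0-v^\parallel j^\parallel)-v^\perp\!\cdot j^\perp\big]\frac{dy}{\sin\chi}.$$
Here $j$ is evaluated at $(\tau-\chi,y)$, and the last product is the Euclidean one in $\mathbb R^4$. The operator $\mathcal A$ commutes with $SU(2)$ and is bounded on $L^\infty H^k$.

From now on $x,y$ also denote spacetime points, with times $\tau,\tau'$. The kernel of $\mathcal A$ is $-\frac1{4\pi}\delta(\varsigma)\,d_xd_y\varsigma$, where $\varsigma=\cos\chi-\cos(\tau-\tau')$. In a chart with conformal factor $e^\ell$, we have $\varsigma=\frac12e^{\ell(x)+\ell(y)}z\cdot z$ with $z=x-y$. The kernel therefore becomes
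$$\frac1{2\pi}\,\mathcal E_+(z)\Big\{v\cdot j-(v\cdot z)\big(j\cdot d\ell(y)\big)+\big(v\cdot d\ell(x)\big)(j\cdot z)\Big\}.\tag{4.1}$$

Suppose that $j$ is conserved and $j^0=0$ at $t=0$. On $\mathcal M$, the first term in (4.1) gives the usual retarded potential. The second gives an exact form, since $2\mathcal E_+(z)z$ is the gradient of the indicator function of the solid cone. The third is a multiple of the flux of $j$ through a past cone, which is zero. Hence $\mathcal A[j]$ solves Maxwell's equations on $\mathcal M$, with source $j$ and zero initial field.

### 4.2. The Coulomb field

The function $\Gamma(\chi)=(\pi-\chi)\cot\chi/4\pi^2$ satisfies $-\Delta_{\mathbb S^3}\Gamma=\delta-1/2\pi^2$. Put
$$\Phi=\Gamma*|\psi_0|^2-Q\,\Gamma(\varrho).$$
On $\mathcal M$, the static potential $\Phi\,d\tau$ has source $|\psi_0|^2\partial_\tau$. Moreover
$$\Phi\,d\tau-\mathcal A[|\psi_0|^2\partial_\tau]=(\beta*|\psi_0|^2)\,d\tau-Q\,\Gamma(\varrho)\,d\tau,\qquad\beta(\tau,\chi)=\Gamma(\chi)-1_{\chi<\tau}\frac{\cot\chi}{4\pi}.$$
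Directly from the formula for $\beta$,
$$|\beta|\lesssim\frac1\tau+\frac1{\pi-\tau},\qquad\int_{\mathbb S^3}|\beta|\,dy\lesssim1.\tag{4.2}$$

The term $\Gamma(\varrho)d\tau$ is the potential of a point charge at spatial infinity, and we change its gauge. Let $\kappa:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $0\le\tau\le\pi$, set
$$b=\kappa\Big(\frac{\tau-\varrho}{\varrho^2}\Big)\Big[\Gamma(\varrho)\,d\tau-\frac1{4\pi}d\big(\kappa(2\varrho-1)\log\varrho\big)\Big].$$
On $\mathcal M$ this is gauge equivalent to $\Gamma(\varrho)d\tau$. It is smooth away from $(0,i^0)$, and
$$\|b\|_K\lesssim1,\qquad|\nabla b|\lesssim\varrho^{-3},\qquad\tau\lesssim\varrho\ \text{ on }\operatorname{supp}b.\tag{4.3}$$

Only the first bound needs proof. With $u=\tau-\varrho$, we have $\pm b\le C(du/\varrho+d\tau)$ on the support of $b$. Both $u$ and $\tau+\varrho$ increase along causal curves. On a curve starting at $u=u_0<0$, we therefore have $\varrho\ge|u_0|/2$ as long as $u\le0$. For $u>0$ we have $\varrho\ge\sqrt u$ on the support. In both ranges $\int du/\varrho\lesssim1$.

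### 4.3. The equation for the spinor

Let $A^f$ be the free Maxwell potential on $\mathbb E$ with $A^f_\tau=0$, $\operatorname{div}A^f=0$, and initial field $F(0)-d(\Phi\,d\tau)$. We write $\|A^f\|_{\mathcal F_k}$ for the norm of this initial field. Define
$$\mathcal N[u,w]=\mathcal A\big[J[u,w]\big]+\big(\beta*\operatorname{Re}\langle u(0),w(0)\rangle\big)d\tau.$$
Apply Section 4.1 to $j=J[\psi]-|\psi_0|^2\partial_\tau$. It shows that a smooth solution on $[0,\pi]\times\mathbb S^3$ of
$$\mathcal D_A\psi=0,\qquad A=A^f+\mathcal N[\psi,\psi]-Qb,\qquad\psi(0)=\psi_0\tag{4.4}$$
solves (MD) on $\mathcal M$ with the prescribed data. This is the gauge in Theorem 1.1.

**Lemma 4.1.** *The initial field of $A^f$ is $F^{df}+\int|\psi_0(y)|^2D^y\,dy$, where $\|D^y\|_{\mathcal F_7}\lesssim\log^8(2+|y|)$.*

*Proof.* Here $D^y$ is the Euclidean Coulomb field of a unit charge at $y$, minus the field on $\mathbb S^3$ of charges $+1$ at $y$ and $-1$ at $i^0$. It is divergence free.

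Let $d_p$ be the chordal distance to $p$, and let $s=d_{i^0}(y)\simeq\langle y\rangle^{-1}$. On $\mathbb S^3$, the Euclidean field has magnitude $s^2/(4\pi d_y^2d_{i^0}^2)$ and follows the circles through $y$ and $i^0$. Near each pole $p$, the two fields agree up to a relative error $O(d_p/s)$. Thus
$$|D^y|\lesssim\sum_{p\in\{y,i^0\}}\min(d_p^{-2},s^{-1}d_p^{-1}).$$
This gives $\|D^y\|_{L^{3/2,\infty}}\lesssim1$ and $\|D^y\|_{L^2}\lesssim s^{-1/2}$. By Bernstein's inequality, $\mu^{-1/2}\|P_\mu D^y\|_{L^2}\lesssim\min(1,(\mu s)^{-1/2})$. Now sum in $\mu$. ∎

We may therefore use $(\psi_0,A^f)$ as the data. We call them *regular* if $\psi_0\in C_c^\infty(\mathbb R^3)$ and $A^f$ is smooth on $\mathbb E$. Regular data are dense.

## 5. Statement of the main estimates

In the first two propositions, the spinors are continuous on a slab $[0,\tau_1]\times\mathbb S^3$ with $\tau_1\le\pi$, and all norms are taken on that slab.

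**Proposition 5.1.** $\ \|\mathcal N[u,w]\|_K\lesssim\|u\|_{X^\sharp}\|w\|_{X^\sharp}$.

**Proposition 5.2.** $\ \|\alpha(\mathcal N[u,\varphi])w\|_N\lesssim\|u\|_{X^\sharp}\|\varphi\|_X\|w\|_{X^\sharp}$.

The next estimate controls the radiated field. For a current $j$ on $\mathcal M$, let $\tilde j=1_{[0,t_1]}(t)\zeta_n^2j$. With $\mathcal P$ the Leray projection on the spatial components, define
$$\mathrm{Rad}_\mu(j)=\sum_\pm\int_{|\xi|\simeq\mu}\big|\mathcal P\hat{\tilde j}(\pm|\xi|,\xi)\big|^2\frac{d\xi}{|\xi|}.$$
By Duhamel's formula, this is comparable to the squared $H^{-1/2}$ norm, at frequency $\mu$ and time $t_1$, of the divergence-free field generated by $\tilde j$.

**Proposition 5.3.** *Let $j,u,w$ be smooth on $\mathcal M$. Suppose that $\pm j\le J[u]+J[w]$ and*
$$\|u\|_X^2+\|w\|_X^2+\|\operatorname{div}j\|_{L^1}\le m.$$
*Then $\mathrm{Rad}_\mu(j)\lesssim_nm^2\log\mu$ for $\mu\ge2$, uniformly in $t_1$.*

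Finally, we treat the free field as part of the linear operator. Let $U_Aa$ be the solution of $\mathcal D_A\varphi=0$ with $\varphi(0)=a$. Let $S_Af$ be the retarded solution of $\mathcal D_A\varphi=f$.

**Theorem 5.4.** *Let $A,A'$ be smooth free potentials as in Section 4.3, with $\mathcal F_7$ norms at most $2R$. For $f$ supported in $0\le\tau\le\pi$,*
$$\|U_Aa\|_X+\|S_Af\|_X\lesssim\|a\|_{L^2}+\|f\|_N,$$
$$\|(U_A-U_{A'})a\|_X+\|(S_A-S_{A'})f\|_X\lesssim\|A-A'\|_{\mathcal F_5}\big(\|a\|_{L^2}+\|f\|_N\big).$$

Propositions 5.1 and 5.3 are proved in Section 8, Proposition 5.2 in Section 9, and Theorem 5.4 in Section 10.

## 6. Proof of the main theorems

### 6.1. Regular data

**Theorem 6.1.** *Let $(\psi_0,A^f)$ be regular with $\|A^f\|_{\mathcal F_7}\le2R$. Suppose that*
$$\epsilon=\|\psi_0\|_{(L^2)^\sharp}+\|\log^8(2+|x|)\psi_0\|_{L^2}$$
*is small depending on $R$. Then (4.4) has a smooth solution on $[0,\pi]\times\mathbb S^3$, and*
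$$\|\psi\|_X\lesssim Q^{1/2},\qquad\Delta_X(\psi;r)\lesssim\Delta_{L^2}(\psi_0;r)+\epsilon\log^{-2}(1/r),\qquad\|\psi\|_{X^\sharp}\lesssim\epsilon.\tag{6.1}$$
*Two such solutions satisfy*
$$\|\psi-\psi'\|_X\lesssim\|\psi_0-\psi_0'\|_{L^2}+\|A^f-A'^f\|_{\mathcal F_5}.\tag{6.2}$$

*Proof.* By finite speed of propagation, $\psi$ vanishes near $(0,i^0)$. We may therefore cut off $b$ smoothly on a sufficiently small set $\{\varrho\lesssim s_0\}$. This makes $b$ smooth and preserves (4.3) uniformly in $s_0$. Picard iteration in $C_\tau H^k$, $k\ge2$, gives a local smooth solution. It continues as long as its $H^2$ norm stays bounded.

**Step 1: Differences.** Let $\psi,\psi'$ be solutions on $[0,\tau_1]$ with $X^\sharp$ norms at most a small constant $\epsilon_1$. In the equation for $\psi'$, we allow $b$ to be replaced by an $SU(2)$-translate $b'$. Write
$$\psi=U_{A^f}\psi_0-iS_{A^f}\,\alpha(\mathcal N[\psi,\psi]-Qb)\psi.$$
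Note that $\mathcal N[\psi,\psi]-\mathcal N[\psi',\psi']=\mathcal N[\psi+\psi',\psi-\psi']$. Apply Theorem 5.4, Propositions 5.1 and 5.2, and (3.2), and absorb the terms with a factor $\epsilon_1^2$. We obtain $\|\psi\|_X\lesssim Q^{1/2}$ and
$$\|\psi-\psi'\|_X\lesssim\|\psi_0-\psi_0'\|_{L^2}+Q^{1/2}\|A^f-A'^f\|_{\mathcal F_5}+\|\alpha(Qb-Q'b')\psi\|_N.\tag{6.3}$$
For $b'=b$ this gives (6.2).

**Step 2: Translations.** Take $\psi'=\psi^g$ in (6.3), with $|g|\le r$. We have $\|A^f-(A^f)^g\|_{\mathcal F_5}\lesssim\log^{-2}(1/r)$.

Put $s=r^{1/6}$. Outside the cone $\{\tau+\varrho\le s\}$, (4.3) gives $|b-b^g|\lesssim r^{1/2}$. The restriction of $\psi$ to this cone has flux at most $\int_{\varrho\le s}|\psi_0|^2$. By (3.2),
$$\|\alpha(b-b^g)\psi\|_N\lesssim\epsilon\log^{-8}(1/r).\tag{6.4}$$
This proves (6.1) on $[0,\tau_1]$, assuming $\|\psi\|_{X^\sharp}\le\epsilon_1$ there.

**Step 3: Bootstrap.** Let $y(\tau_1)$ be the $X^\sharp$ norm of $\psi$ on $[0,\tau_1]$. On $[\tau_1,\tau_1+h]$, the smooth function $\psi$ is the free wave with data $\psi(\tau_1)$ plus a Duhamel term. The source of this term tends to zero in $L^2H^1$ as $h\to0$.

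Hence $y(h)\lesssim\epsilon$ and $y(\tau_1+h)\lesssim y(\tau_1)+\epsilon$ for small $h$, uniformly on compact subintervals of the interval of existence. If $\epsilon\ll\epsilon_1$, Step 2 restores the bound $y\le C\epsilon$ after each increment. So (6.1) holds on the whole interval of existence.

**Step 4: Higher regularity.** Let $Z$ denote the generators of $SU(2)$. Suppose that $\|Z^a\psi\|_X$ is bounded uniformly in $\tau_1$ for all $a<k$, and put $y_k=\|Z^k\psi\|_X$. For $a<k$ we have
$$\Delta_X(Z^a\psi;r)\lesssim\min(\|Z^a\psi\|_X,\ r\|Z^{a+1}\psi\|_X),$$
and therefore $\|Z^a\psi\|_{X^\sharp}\le C\log^{1/2}(2+y_k)$.

Apply $Z^k$ to (4.4). The terms containing $Z^k\psi$ are absorbed as in Step 1. The other cubic terms are bounded by Proposition 5.1, and the derivatives of $A^f$ and $b$ are bounded functions. Thus $y_k\le C\log^{3/2}(2+y_k)$, where $C$ depends on $k$ and the data but not on $\tau_1$. All Sobolev norms stay bounded, so the solution extends to $\tau=\pi$. ∎

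### 6.2. Smooth data

Given smooth data satisfying (1.1) and a ball $\mathcal B\subset\mathbb R^3$, we construct arbitrarily close regular data that agree with them on $\mathcal B$.

First cut off $\psi_0$ far outside $\mathcal B$ and mollify $A^f$. The resulting error in $F(0)$ is divergence free on $2\mathcal B$ and small in $C^\infty(2\mathcal B)$. Write it as the curl of a small smooth potential. Cut off this potential outside $\mathcal B$, and add its curl to the initial field of $A^f$.

Theorem 6.1 now gives a smooth solution in the domain of dependence of $\mathcal B$. Pass to the temporal gauge with a fixed $A(0)$. By uniqueness of smooth solutions, the solutions for different balls agree on overlaps. Together with time reversal, this proves Theorem 1.1(1).

### 6.3. Continuous dependence on the data

By (6.2) and Lemma 4.1, the map from the data to $\psi\in X$ extends to all data satisfying (1.1). The flux bound gives the Lipschitz estimate in $L_t^\infty L^2_x$.

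By (2.4) and (6.1), $\Delta_X(\psi;r)\lesssim\log^{-\theta}(1/r)$ uniformly. Convergence in $X$ therefore implies convergence in $X^\sharp$. By Proposition 5.1 and (3.2), both $A$ and $\alpha(A)\psi$ converge in $L^1$. So the limits are distributional solutions.

It remains to treat $F$. In $B_{n/4}\cap\{t\ge0\}$, it agrees with the solution of Maxwell's evolution equations with data $F(0)$ and current $\zeta_n^2J[\psi]$. The free evolution of $F^{df}$ depends continuously on the data in $\dot H^{-1/2}$. The curl-free part is controlled locally by Gauss's law and elliptic regularity. Also, $J[\psi]$ depends continuously on the data in $L^\infty L^1$. It therefore suffices to prove, uniformly for regular data and large $\mu$, that
$$\mathrm{Rad}_\mu(J[\psi])+\|P_\mu(\zeta_n^2|\psi|^2)\|_{L^\infty H^{-3/2}}^2\lesssim_n(\log\mu)^{1-4\theta}.\tag{6.5}$$
Here $P_\mu$ is the Euclidean projection. The right side is summable over dyadic $\mu$ because $\theta>1/2$.

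Let $r=\mu^{-1/10}$. Let $(\psi',A')$ be the solution with the same $\psi_0$ and with $A^f$ truncated to frequencies at most $r^{-1/4}$. Put $\varphi=\psi'-\mathsf P_r\psi'$. Then
$$J[\psi]=\big(J[\psi]-J[\psi']\big)+J[\varphi]+J[\mathsf P_r\psi',\,2\psi'-\mathsf P_r\psi'].$$

The first current is conserved, and $\|\psi-\psi'\|_X\lesssim\log^{-2}\mu$. By (2.1), Proposition 5.3 applies to it with $m\lesssim\log^{-2}\mu$.

For the second, we have $\|\varphi\|_X\lesssim\log^{-\theta}\mu$. Moreover, $\mathcal D_{A'}\varphi$ is an average of the functions $-i\alpha(A'-A'^g)\psi'^g$ over $|g|\le r$. The free part of $A'-A'^g$ is $O(r^{1/2})$ in $L^\infty$ by Bernstein's inequality. Proposition 5.2 and (6.4) handle the other parts. Thus $\|\mathcal D_{A'}\varphi\|_N\lesssim\log^{-\theta}\mu$. Since $\operatorname{div}J[\varphi]=2\operatorname{Re}\langle\varphi,\mathcal D_{A'}\varphi\rangle$, Proposition 5.3 applies with $m\lesssim\log^{-2\theta}\mu$.

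For both of these currents, the density term in (6.5) is $O(m^2)$ by Bernstein's inequality. The third current is $O_n(r^{-3})$ in $L^\infty L^2$ on the support of $\zeta_n$, so it contributes $O_n(r^{-6}/\mu)$. This proves (6.5) and Theorem 1.1(2).

### 6.4. Modified scattering

For regular data, $\mathcal D_0\psi$ is bounded on $[0,\pi]\times\mathbb S^3$. Let $\varphi$ be a free wave of unit charge. By conformal invariance, for $T'>T$,
$$\Big|\big[\langle\varphi(t),\psi(t)\rangle_{L^2}\big]_{T}^{T'}\Big|\le\int_{t>T}|\langle\varphi,\mathcal D_0\psi\rangle|\lesssim\|1_{t>T}\mathcal D_0\psi\|_{L^2(\mathbb E)}.$$
The right side tends to zero as $T\to\infty$, so $\psi$ scatters. Scattering is preserved under limits in $L_t^\infty L_x^2$. This completes the proof of Theorem 1.1. ∎

### 6.5. Proof of Theorem 1.2

The example is a narrow beam that starts abruptly. The lower bound is the double logarithm familiar from the physics of soft collinear radiation.

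Fix $a\in C_c^\infty(\{|x|<1\})$ with $\|a\|_{L^2}=1$, and a unit spinor $e_+$ with $\alpha^3e_+=e_+$. For a small fixed $c>0$ and $\lambda\to\infty$, take
$$\psi_0=Q^{1/2}\lambda^{3/2}a(\lambda x)e^{i\lambda^3x_3}e_+,\qquad Q=\frac c{\log\lambda},\qquad F^{df}=0.$$
Then $\|\psi_0\|_\theta^2\lesssim Q\log^{2\theta}\lambda$ for $\theta\ge0$, and $\|F(0)\|_{H^{-1/2}}^2\lesssim Q^2\log\lambda$. Both tend to zero if $\theta<1/2$.

We also have $\epsilon^2\lesssim c$ and $\|A^f\|_{\mathcal F_7}\lesssim Q$. So Sections 6.1 and 6.2 give a global smooth solution. To estimate its current for $t\le1$, we may use regular data that agree with these on a large ball. With $\psi_L=U_0\psi_0$, Theorem 5.4 and Proposition 5.1 give $\|\psi-\psi_L\|_X\lesssim cQ^{1/2}$. Apply Proposition 5.3 with $t_1=1$, $n=3$ and $m\lesssim cQ$:
$$\sum_{2\le\mu\le\lambda^{1/4}}\mathrm{Rad}_\mu\big(J[\psi]-J[\psi_L]\big)\lesssim c^2Q^2\log^2\lambda=c^4.$$

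By Plancherel's theorem, $\psi_L(t,x)=\psi_0(x-te_3)+O_{L^2}(Q^{1/2}/\lambda)$ for $0\le t\le1$. For $|\xi|\lesssim\lambda^{1/4}$, the Fourier transform of $J[\psi_L]$ therefore differs by $O(Q\lambda^{-3/4})$ from that of a point charge $Q$ moving along $(t,te_3)$. With $z=1-\xi_3/|\xi|$, we get
$$\sum_{2\le\mu\le\lambda^{1/4}}\mathrm{Rad}_\mu(J[\psi_L])\gtrsim Q^2\int_4^{\lambda^{1/5}}\frac{dk}k\int_0^2(2-z)\sin^2\Big(\frac{kz}2\Big)\frac{dz}z-o(1)\gtrsim Q^2\log^2\lambda=c^2.$$

For small $c$, the divergence-free part of $F(1)$ thus has $H^{-1/2}$ norm $\gtrsim c$. In $|x|>2$ we have $F(1)=F(0)$, which is $O(Q)$ in $L^2$ there. The lower bound on $|x|<3$ follows. ∎

## 7. Interlude: Free waves along causal curves

In this section $\varphi$ solves $\mathcal D_0\varphi=0$ on $\mathbb R^{1+3}$ with data $f$.

**Lemma 7.1.** *For every causal curve $\gamma$ and every $T>0$,*
$$\int_\gamma(1_{|t|\le T}\mathcal E)*J[\varphi]\lesssim\int\log(2+T|\xi|)\,|\hat f(\xi)|^2d\xi.$$

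*Proof.* By time reversal it suffices to treat $\mathcal E_+$. By density we may assume $\hat f\in C_c^\infty(\mathbb R^3\setminus0)$. Let $\Pi(\omega)=\frac12(1+\omega_j\alpha^j)$. Fourier inversion gives
$$\varphi(t,x)=\int_{\mathbb S^2}\partial_sH(t-\omega\cdot x,\omega)\,d\omega,\qquad H(s,\omega)=\frac i{(2\pi)^3}\int_{\mathbb R}e^{-iks}\,\Pi(\omega)\hat f(k\omega)\,k\,dk.$$

**Step 1: The isometry.** Let $h(a,\omega)$ be smooth and compactly supported on $[0,\infty)\times\mathbb S^2$, with $h(0,\omega)=0$. Define
$$\mathcal Th(\rho,n)=\rho\int_{\mathbb S^2}\partial_ah\big(\rho(1-\omega\cdot n),\omega\big)\,d\omega.$$
We claim that
$$\iint|\mathcal Th|^2\frac{d\rho}\rho\,dn=4\pi^2\iint|h|^2\frac{da}a\,d\omega.\tag{7.1}$$

Let $Y_l$ be a spherical harmonic of degree $l$, and $L_l$ the Legendre polynomial. For $\operatorname{Re}z>0$, the Funk–Hecke and Rodrigues formulas give $\mathcal T(a^zY_l)=m_l(z)\rho^zY_l$, where
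$$m_l(z)=2\pi z\int_{-1}^1(1-c)^{z-1}L_l(c)\,dc=2\pi\,2^z\prod_{p=1}^l\frac{p-z}{p+z}.$$
The Mellin transform $\int ha^{-z}\,da/a$ is holomorphic for $\operatorname{Re}z<1$ and decays rapidly on vertical lines. Invert it on $\operatorname{Re}z=\frac12$, apply $\mathcal T$, and shift the contour to $\operatorname{Re}z=0$. There $|m_l|=2\pi$, so Plancherel's theorem gives (7.1).

**Step 2: Integration along the curve.** Fix a point $(t,x)$ of $\gamma$ with tangent vector $v=(v^0,\mathbf v)$, and put $s_\omega=t-\omega\cdot x$. Set
$$h(a,\omega)=\alpha(v)^{1/2}\big(H(s_\omega,\omega)-H(s_\omega-a,\omega)\big).$$
Then $\mathcal Th(\rho,n)=\rho\,\alpha(v)^{1/2}\varphi(t-\rho,x-\rho n)$. For $\rho\le T$ only the values $a\le2T$ enter, so we may cut off $h$ to $a\le3T$. Since $\Pi\alpha(v)\Pi=(v^0-\omega\cdot\mathbf v)\Pi$, (7.1) gives
$$v\cdot\big((1_{|t|\le T}\mathcal E_+)*J[\varphi]\big)\lesssim\int_{\mathbb S^2}\int_0^{3T}(v^0-\omega\cdot\mathbf v)\,|H(s_\omega,\omega)-H(s_\omega-a,\omega)|^2\frac{da}a\,d\omega.$$
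The factor $v^0-\omega\cdot\mathbf v\ge0$ is the derivative of $s_\omega$ along $\gamma$. The integral along $\gamma$ is therefore bounded by a constant times
$$\int_0^{3T}\|H-H(\cdot-a)\|_{L^2(\mathbb R\times\mathbb S^2)}^2\frac{da}a.$$
Plancherel's theorem finishes the proof. ∎

After mollification, the bound holds uniformly in the frequency.

**Proposition 7.2.** *For $M\ge2$, we have $\Lambda_n(\eta_M*J[\zeta_n\varphi])\le C_n\log M\,\|f\|_{L^2}^2$.*

*Proof.* Constants may depend on $n$. Lemma 7.1 treats the frequencies $|\xi|\le M^{20}$, so assume that $\hat f$ vanishes there.

Let $j_\gamma$ be the current of integration along $\gamma$. We must bound $\int V\cdot J[\varphi]$, where $V=\zeta_n^2\,\eta_M*\mathcal E*j_\gamma$. This 1-form is causal and compactly supported, and $\|V\|_{C^1}\lesssim M^5$.

**Step 1: Reduction to one direction.** Partition $\mathbb S^2$ into caps of size $M^{-5}$. The plane wave representation splits $\varphi$ into orthogonal free waves $\varphi_\omega$, indexed by the centers of the caps.

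Convolve $V$ in space with a probability density of width $M^{-6}$ and Fourier support in $|\xi|\le M^6$. This preserves causality and changes $V$ by $O(1)$ in $L^\infty$. For the resulting nonnegative quadratic form, each $\varphi_\omega$ interacts with only $O(1)$ others. Hence
$$\int V\cdot J[\varphi]\lesssim\sum_\omega\int V\cdot J[\varphi_\omega]+\|f\|_{L^2}^2.$$

**Step 2: Transport.** Normalize $\varphi_\omega$ to have unit charge, and put $k=(1,\omega)$ and $J=J[\varphi_\omega]$. Since $\|(1-\Pi(\omega))\varphi_\omega(t)\|_{L^2}\lesssim M^{-5}$, we have $\|J-kJ^0\|_{L^\infty L^1}\lesssim M^{-5}$.

Let $\Theta(x)=\int_{-\infty}^0k\cdot V(x+sk)\,ds$. Then $\Theta\ge0$, $k\cdot d\Theta=k\cdot V$ and $|d\Theta|\lesssim M^5$. Integrating over $|t|\le2n$ and using conservation of $J$, we obtain
$$\int V\cdot J=\int J\cdot d\Theta+O(1)\le\sup\Theta+O(1).$$

**Step 3: The bound for $\Theta$.** Let $z=(z^0,\mathbf z)$ and $u=k\cdot z$, and let $z_\perp$ be the part of $\mathbf z$ orthogonal to $\omega$. Then
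$$(z+sk)\cdot(z+sk)=u\,(z^0+\omega\cdot\mathbf z+2s)-|z_\perp|^2.$$
So the integral of $\mathcal E(z+sk)\,ds$ over a bounded region is at most $|u|^{-1}$. It vanishes unless $|z_\perp|^2\lesssim|u|\lesssim1$.

Averaging $z_\perp$ at scale $1/M$ gains a factor $\min(1,M^2|u|)$. Along $\gamma$ the variable $u$ is monotone, and $k\cdot j_\gamma$ is the measure $|du|$. Therefore
$$\sup\Theta\lesssim\int_{|u|\lesssim1}\min(1,M^2|u|)\frac{du}{|u|}\lesssim\log M.\qquad∎$$

## 8. Proof of the bilinear estimates

**Lemma 8.1.** *If $u$ is an $r$-atom, then $\Lambda_2(J[\zeta_2u^g])\lesssim\log(1/r)$ for all $g\in G$. Moreover,*
$$\int_0^\pi\sup_{\tau'}\big\||\beta(\tau)|*|u(\tau')|^2\big\|_{L^\infty}d\tau\lesssim\log(1/r).\tag{8.1}$$

*Proof.* By (4.2), the integrand in (8.1) is bounded by a constant times $\min(\tau^{-1}+(\pi-\tau)^{-1},r^{-6})$. This proves (8.1).

Let $J=J[\zeta_2u^g]$. Both $J$ and its derivatives tangent to the $\tau$-slices are $O(r^{-6})$. We have
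$$\mathcal E*J=\frac12\sum_\pm\iint J(t\pm\rho,x+\rho n)\,\rho\,d\rho\,dn.$$
As in Glassey–Strauss [GS], write any derivative as a tangential derivative plus a smooth multiple of the derivative along the generator $(\pm1,n)$. This is possible because the slices are spacelike. Integrating the second part by parts in $\rho$ shows that $\mathcal E*J$ has Lipschitz constant $O(r^{-6})$ on bounded sets.

Hence $\Lambda_2(J)\le\Lambda_2(\eta_M*J)+Cr^{-6}/M$. Take $M=r^{-6}$ and use the definition of $X$. ∎

### 8.1. Localization of the kernel

Take a fine smooth partition of unity $\sum\vartheta_p^2=1$ on $[0,\pi]\times\mathbb S^3$. Consider two points $x,y$ in the support of the kernel of $\mathcal A$.

If $\chi\le\pi/2$, both points lie in the ball $B_2$ of the chart centered at their midpoint. If $\chi>\pi/2$, first apply to $x$ the element $(-\pi,-1)\in G$. This changes the sign of $\varsigma$ and puts $x$ on the past cone of $y$, at distance $\pi-\chi$. So, with this identification where needed, (4.1) gives a finite sum
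$$\mathcal A[j]=\sum_{p,q}\pm\frac{\vartheta_p^2}{2\pi}\,\mathcal E_\pm*(\vartheta_q^2j)+\mathcal R[j].\tag{8.2}$$
In each term, both cutoffs are supported in the ball $B_2$ of a chart. The remainder $\mathcal R$ collects the last two terms of (4.1).

If $\pm j\le J$, then
$$\|\mathcal R[j]\|_K\lesssim\mathrm{Fl}(J).\tag{8.3}$$
Indeed, the second term of (4.1) is dominated by a constant times $\int\mathcal E_\pm(z)|v\cdot z|J^0(y)\,dy$. A causal curve crosses each half-cone at most once, so the integral of this along the curve is $O(\int J^0)$. The third term is dominated by a constant times $v^0$ times the flux of $J$ through a cone.

Every term of (8.2), including those in $\mathcal R$, is a sum of convolutions with $\mathcal E_\pm$ between smooth cutoffs. The dual of the energy estimate for the wave equation therefore gives
$$\|\mathcal A[j]\|_{L^2}\lesssim\|j\|_{L^2H^{-1}}.\tag{8.4}$$

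### 8.2. Proof of Proposition 5.1

Let $u$ be an $r$-atom and $w$ an $r'$-atom. By (2.1), (8.2), (8.3) and Lemma 8.1,
$$\|\mathcal N[u,w]\|_K\lesssim s\log(1/r)+s^{-1}\log(1/r')$$
for every $s>0$. Optimize in $s$ and sum using (3.3). ∎

### 8.3. Proof of Proposition 5.3

Write $j$ for $\tilde j$, and put $J=J[\zeta_nu]+J[\zeta_nw]$ and $q=\operatorname{div}j$. Then $\|j\|_{L^\infty L^1}\lesssim m$, and $q$ is a measure of mass $O_n(m)$.

On the light cone in frequency space, the longitudinal component of $\hat j$ equals $\mp\hat j^0+\hat q/(i|\xi|)$. Therefore
$$|\mathcal P\hat j|^2\le-\hat j\cdot\overline{\hat j}\pm2\operatorname{Re}\frac{\overline{\hat j^0}\,\hat q}{i|\xi|}.$$
Insert a smooth radial frequency cutoff and return to physical space. The standard bound for the half-wave kernel gives
$$\mathrm{Rad}_\mu\lesssim\iint k_\mu(x-y)\Big(|j(x)\cdot j(y)|+\mu^{-1}|j^0(x)||q(y)|\Big),\qquad k_\mu(t,x)=\frac{\mu^2}{\langle\mu t\rangle\langle\mu(|t|-|x|)\rangle^{10}}.$$

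The second term is bounded by a constant times $m^2\int_{|t|\lesssim1}\mu\langle\mu t\rangle^{-1}dt\lesssim m^2\log\mu$.

For the first term, (2.2) gives $|j(x)\cdot j(y)|\le J(x)\cdot J(y)$. We have $\eta_M*\mathcal E\gtrsim M^2\langle Mt\rangle^{-1}$ within distance $c/M$ of the cone. So on bounded sets
$$k_\mu\lesssim1+\sum_{2\le M\le\mu}\frac M\mu\,\eta_M*\mathcal E,$$
with $M$ dyadic. By Lemma 3.1,
$$\int J\cdot(\eta_M*\mathcal E*J)\le\Lambda_n(\eta_M*J)\,\mathrm{Fl}(J)\lesssim_nm^2\log M.$$
Summing in $M$ completes the proof. ∎

## 9. Proof of the trilinear estimate

By (3.3), we may assume that $u$ is an $r$-atom, $w$ is an $r'$-atom and $\|\varphi\|_X=1$. With $L=\log(1/r)$ and $L'=\log(1/r')$, we must show
$$\|\alpha(\mathcal N[u,\varphi])w\|_N\lesssim(LL')^{1/2}.\tag{9.1}$$

**Step 1: The Coulomb term.** In the definition of $N$, take
$$V=(|\beta|*|u(0)|^2)\,d\tau,\qquad h=(|\beta|*|\varphi(0)|^2)^{1/2}|w|.$$
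By (8.1) and Fubini's theorem, $\|V\|_K\lesssim L$ and $\|h\|_{L^2}^2\lesssim L'$.

**Step 2: High frequencies of $\varphi$.** Let $r''=(rr')^3$. Then $\|(1-\mathsf P_{r''})\varphi\|_{L^2H^{-1}}\lesssim r''$. By (8.4) and the $C^1$ bounds on $u$ and $w$,
$$\big\|\alpha\big(\mathcal A[J[u,(1-\mathsf P_{r''})\varphi]]\big)w\big\|_{L^2}\lesssim r^{-3}r'^{-3}r''=1.$$
This is acceptable by (3.2). We may now assume that $\varphi$ is an $r''$-atom. Note that $\log(1/r'')\lesssim\max(L,L')$.

**Step 3: The main term.** The contribution of $\mathcal R$ is $O(1)$ by (8.3) and (3.2). Consider one of the other terms of (8.2), and let $f$ be its contribution to $\alpha(\mathcal A[J[u,\varphi]])w$. Put $V_u=\vartheta_p^2\,\mathcal E*J[\vartheta_qu]$, and define $V_\varphi$ in the same way. By (2.3) and Cauchy–Schwarz,
$$|\langle e,f\rangle|\lesssim(V_u\cdot J[e])^{\frac12}(V_\varphi\cdot J[w])^{\frac12}+(V_\varphi\cdot J[e])^{\frac12}(V_u\cdot J[w])^{\frac12}.$$

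Lemma 8.1 gives $\|V_u\|_K\lesssim L$ and $\|V_\varphi\|_K\lesssim\max(L,L')$. Since $\mathcal E$ is even, the convolution in $\int V_u\cdot J[w]$ can be placed on either current, and likewise for $V_\varphi$. Lemmas 3.1 and 8.1 therefore give
$$\int V_\varphi\cdot J[w]\lesssim L',\qquad\int V_u\cdot J[w]\lesssim\min(L,L').$$
It follows that
$$\|f\|_N\lesssim(LL')^{1/2}+\max(L,L')^{1/2}\min(L,L')^{1/2}.$$
This proves (9.1) and Proposition 5.2. ∎

## 10. Solvability of the covariant Dirac equation

We now prove Theorem 5.4. Let $U_0(\tau)$ be the free group on $L^2(\mathbb S^3)$, and define
$$Y=U_0B^{1/2}_{2,1}(\mathbb R;L^2),\qquad Y'=U_0B^{-1/2}_{2,1}(\mathbb R;L^2).$$
Fix $\vartheta\in C_c^\infty(\mathbb R)$ equal to $1$ on $I$. We use three standard facts about these spaces.

- The Duhamel operator $f\mapsto\vartheta\int_0^\tau U_0(\tau-\tau')f\,d\tau'$ maps $Y'$ to $Y$.
- Every $\varphi\in Y$ is an integral $\int e^{i\rho\tau}\varphi_\rho\,d\rho$ of free waves $\varphi_\rho$, with $\int\|\varphi_\rho(0)\|_{L^2}d\rho\lesssim\|\varphi\|_Y$. Hence $\|\varphi\|_X\lesssim\|\varphi\|_Y$.
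- With $\mathcal H=\{\varphi\in L^2:\mathcal D_0\varphi\in L^2\}$, we have $Y=(L^2,\mathcal H)_{1/2,1}$ and $Y'=(L^2,\mathcal H^*)_{1/2,1}$. By interpolation, both spaces are stable under smooth cutoffs, and in a chart they agree locally with their Minkowski versions.

### 10.1. The free field

**Lemma 10.1.** $\ \|\vartheta\,\alpha(A)\varphi\|_{Y'}\lesssim\|A\|_{\mathcal F_5}\|\varphi\|_Y$.

*Proof.* **Step 1: Reduction to Minkowski space.** Take one dyadic piece of $A$, at frequency $\mu$, whose initial field has unit $H^{-1/2}$ norm. Let $a$ be a smooth localization of this piece to a chart.

Since $A$ is divergence free on $\mathbb E$, the flat divergence of $a$ involves no derivatives of $A$. So each component $c$ of $a$, and also $c=\operatorname{div}a$, satisfies
$$\|c\|_{H^s(\mathbb R^4)}+\|\Box c\|_{H^{s-1}(\mathbb R^4)}\lesssim_s\mu^{s-1/2}\qquad(s\in\mathbb R).$$
Let $a_\nu$ be the part of $a$ at spacetime frequency $\nu\ge1$. Define a scalar function $p$ by $\hat p=|\hat a_\nu|+|\widehat{\operatorname{div}a_\nu}|$. Then
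$$\nu^{1/2}\big\|\langle|\xi_0|-|\xi|\rangle\,\hat p\big\|_{L^2}\lesssim\min(\nu/\mu,\mu/\nu).$$
Normalize the left side to be $1$. It suffices to prove $\|\alpha(a_\nu)\varphi\|_{Y'}\lesssim\log^5(2\nu)\|\varphi\|_Y$.

**Step 2: The null structure.** Pair $\alpha(a_\nu)\varphi$ with a test spinor. Decompose the test spinor, $a_\nu$ and $\varphi$ into half-waves with dyadic spatial frequencies $\lambda_0,\lambda_1,\lambda_2\ge1$ and modulations $d_0,d_1,d_2\ge1$. Put $\lambda=\min\lambda_i$ and $d=\max d_i$.

We claim that the symbol of the trilinear form is $O((d/\lambda)^{1/2}\hat p)$. This is trivial if $d\gtrsim\lambda$. Otherwise the three directions of propagation $\omega_i$ make angles $O((d/\lambda)^{1/2})$ with each other [GO, Section 7.1]. The identity $\alpha^j\Pi(\omega)=\omega^j+\Pi(-\omega)\alpha^j$ of [DFS] gives
$$|\Pi(\omega_0)\alpha(\hat a_\nu)\Pi(\omega_2)|\lesssim|(1,\omega_2)\cdot\hat a_\nu|+|\omega_0-\omega_2||\hat a_\nu|.$$
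In the first term, replace $(1,\omega_2)$ by the normalized spacetime frequency of $a_\nu$. The error is acceptable, and what remains is $O(\nu^{-1}|\widehat{\operatorname{div}a_\nu}|)$. This proves the claim.

**Step 3: The product estimate.** We may now replace all Fourier transforms by their absolute values. Split the dyadic piece of $p$ into spatial frequency cubes $\mathcal C$ of side $\lambda$. The improved Strichartz estimate of Klainerman–Tataru [KT], at its logarithmic endpoint, reads
$$\Big(\sum_{\mathcal C}\|P_{\mathcal C}p\|_{L^2L^\infty}^2\Big)^{1/2}\lesssim\big(d_1\lambda\nu\log(2\nu)\big)^{1/2}\|p\|_{L^2}.$$
Indeed, for $d_1=1$ the $TT^*$ kernel is $O(\lambda^3\langle\lambda^2t/\nu\rangle^{-1}\langle t\rangle^{-10})$, whose integral in $t$ is $O(\lambda\nu\log(2\nu))$. The general case follows by Cauchy–Schwarz in the modulation.

Place the spinor of larger modulation in $L^2$ and the other one in $L^\infty L^2$. Use orthogonality of the cubes and $d\le d_1\max(d_0,d_2)$. For $L^2$-normalized spinors, the form is then bounded by a constant times
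$$(d_0d_2)^{1/2}\log^{1/2}(2\nu)\ \nu^{1/2}d_1\|p\|_{L^2}\lesssim(d_0d_2)^{1/2}\log^{1/2}(2\nu).$$

The sums over $d_1$, over $\lambda_1$ and over $d_0\le\nu^4$ each cost $O(\log(2\nu))$. So does the sum over $(\lambda_0,\lambda_2)$, by Schur's test, since these two frequencies are comparable or both $O(\nu)$. For $d_0>\nu^4$, the bound $\|a_\nu\|_{L^\infty}\lesssim\nu^{3/2}$ suffices. ∎

### 10.2. Proof of Theorem 5.4

**Step 1: Homogeneous solutions.** Split $A=A_{lo}+A_{hi}$ at a frequency depending only on $R$, so that $\|A_{hi}\|_{\mathcal F_5}$ is small and $\|A_{lo}\|_{L^\infty}\lesssim1$. By Lemma 10.1 and a Neumann series, solutions of $\mathcal D_{A_{hi}}w=f$ satisfy, after restriction to $I$,
$$\|w\|_Y\lesssim\|w(0)\|_{L^2}+\|f\|_{Y'}.\tag{10.1}$$

Now let $\mathcal D_Aw=f$, and let $w_1$ solve $\mathcal D_{A_{hi}}w_1=f$ with the same data. Then $\mathcal D_A(w-w_1)=-i\alpha(A_{lo})w_1$. Unitarity of the flow gives $\|w\|_{L^2}\lesssim\|w_1\|_{L^2}$. Since $L^2\subset Y'$, we may treat $\alpha(A_{lo})w$ as a source, and (10.1) holds for $\mathcal D_A$ as well.

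Taking $f=0$ gives the bound for $U_A$. Taking $f=-i\alpha(A-A')U_{A'}a$ and zero data gives the bound for $U_A-U_{A'}$.

**Step 2: Sources in $N$.** Let $V,h$ be as in the definition of $\|f\|_N$, with $\|V\|_K=1$. Mollify over $G$, and let $W=\tau+\eta*W_V$ as in (3.1). By Cauchy–Schwarz and Fatou's lemma, it suffices to treat smooth $f$, supported in $-\frac12\le\tau\le\pi+\frac12$, such that
$$|\langle e,f\rangle|\le h\,(dW\cdot J[e])^{1/2}.$$

The level sets $\Sigma_s=\{W=s\}$ are smooth spacelike Cauchy surfaces. Those that meet $\operatorname{supp}f$ lie in $I\times\mathbb S^3$, and their parameters $s$ lie in an interval of bounded length.

Put $\phi=\alpha(dW)^{-1}f$. Taking $e=\phi$ above gives $dW\cdot J[\phi]\le h^2$. Let $\varphi_s$ solve $\mathcal D_A\varphi_s=0$ with $\varphi_s=\phi$ on $\Sigma_s$. Then
$$S_Af=\int1_{\{W>s\}}\varphi_s\,ds.$$
By charge conservation and the coarea formula,
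$$\int\|\varphi_s(0)\|_{L^2}^2ds=\int dW\cdot J[\phi]\le\|h\|_{L^2}^2.$$
Multiplication by $1_{\{W>s\}}$ does not increase the $X$ norm. So Step 1 and Cauchy–Schwarz in $s$ give $\|S_Af\|_X\lesssim\|h\|_{L^2}$.

**Step 3: Differences.** Define $\varphi_s'$ in the same way for $A'$, and write $\varphi_s=U_Aa_s$ and $\varphi_s'=U_{A'}a_s'$. On $\Sigma_s$ we have $U_A(a_s-a_s')=(U_{A'}-U_A)a_s'$. Taking the flux through $\Sigma_s$ and using Step 1, we find
$$\|a_s-a_s'\|_{L^2}\lesssim\|A-A'\|_{\mathcal F_5}\|a_s'\|_{L^2}.$$
By Step 1 again, $\|\varphi_s-\varphi_s'\|_X$ obeys the same bound. Integration in $s$ completes the proof. ∎
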